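\documentclass[final,3p,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PG}{\mathrm{PG}}

\begin{document}
\begin{frontmatter}
\title{One-weight codes with simplex parameters\\ over every odd alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spreads of finite vector spaces give one-weight codes of length $(s^d-1)/(s-1)$, size $s^d$, and distance $s^{d-1}$ over alphabets of prime-power size~$s$. We prove that equidistant codes with these parameters exist over every alphabet of odd size~$s$, for all $d$ in an infinite arithmetic progression. Equivalently, for every odd~$s$ there are affine designs with the parameters of the points and hyperplanes of an affine space of order~$s$. The conjecture that the order of an affine design is a prime power thus fails for every odd number that is not a prime power.
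\end{abstract}

\begin{keyword}
one-weight codes \sep equidistant codes \sep spreads \sep affine designs \sep orthogonal arrays \sep generalized Hadamard matrices
\MSC[2020] 05B05 \sep 05B15 \sep 05B20 \sep 94B25
\end{keyword}
\end{frontmatter}

\section{Introduction}

An $(m,M,\delta)_s$ \emph{equidistant code} is a set of $M$ words of length~$m$ over an alphabet of size~$s$ with all pairwise Hamming distances equal to~$\delta$. After translating one codeword to zero, it becomes a one-weight code. We say that the code has \emph{simplex parameters} if
\begin{equation}\label{eq:par}
m=\frac{s^d-1}{s-1},\qquad M=s^d,\qquad \delta=s^{d-1}
\end{equation}
for some $d\ge2$. Such a code attains both the Plotkin bound and Delsarte's bound $M\le m(s-1)+1$ for codes with one distance. Its words are the rows of an orthogonal array of strength~$2$ attaining the Rao bound. Its coordinates are the parallel classes of an \emph{affine design} of order~$s$, that is, a resolvable $2$-design with $s$ blocks in each class in which non-parallel blocks meet in a constant number of points; see \cite{BJL,SZ,Stinson}.

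Krotov and Mogilnykh~\cite{KM} described additive one-weight codes over finite fields by special subspace coverings, called multispreads, and studied their parameters. In that description, the parameters~\eqref{eq:par} correspond to ordinary spreads, and the size of the alphabet is a prime power from the start. Once additivity is dropped, the first question is whether this restriction is real.

\begin{problem}\label{pr:main}
For which $s$ does an equidistant code with parameters~\eqref{eq:par} exist for some $d\ge2$?
\end{problem}

For $d=2$, this is the existence problem for affine planes. Shrikhande~\cite{Sh53} found necessary conditions of Bruck--Ryser type, which exclude $s=6$ for every~$d$. To our knowledge, every affine design in the literature is a Hadamard $3$-design or has the parameters of an affine space over a finite field. The conjecture that there are no others is associated with Shrikhande's survey~\cite{Sh76}; see also~\cite{BJL}. We solve Problem~\ref{pr:main} for all odd~$s$.

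\begin{theorem}\label{th:main}
For every odd $s\ge3$, there is an infinite arithmetic progression of integers~$d$ for which an equidistant code with parameters~\eqref{eq:par} exists. Moreover, every two coordinates of this code contain each pair of symbols exactly $s^{d-2}$ times, so the code is an affine design of order $s$ on $s^d$ points.
\end{theorem}

\begin{remark}
The values of~$d$ given by the proof are very large, and we do not estimate them. Even alphabets are not treated here. Along the way (Proposition~\ref{p:GH}), we construct a generalized Hadamard matrix over~$\ZZ_s$ whose order is a power of~$s$. Such matrices were conjectured not to exist unless $s$ is a prime power; see~\cite{Kido}.
\end{remark}

The proof uses several classical ideas. Sums of labelled subspaces go back to McFarland~\cite{McF} and Dillon~\cite{Dillon}. The simulation of a minus sign by Gauss sums is due to Butson~\cite{Butson}. Products $ab$ and $ab^*$ are the standard source of homometric pairs~\cite{RS}. We turn signed solutions into actual ones by adding a complete solution, as Graver and Jurkat~\cite{GJ} and Wilson~\cite{Wilson} did for designs. Finally, stacking generalized Hadamard matrices is the method of Bose and Bush~\cite{BB}. By itself, that method reduces a large array to a smaller one and always leaves a remainder; our main task is to remove the remainder.

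Section~\ref{s:pieces} restates the problem in terms of partial functions, called pieces. In Section~\ref{s:constr}, we construct finitely many sparse orthogonal matrices over a cyclic group of order~$s$. In Section~\ref{s:switch}, these matrices are used as switchings that enlarge the supports of pieces, and we find sufficient conditions for all supports to become full. Section~\ref{s:GH} derives generalized Hadamard matrices from this, and Section~\ref{s:proof} completes the proof.

\section{Pieces and equidistant codes}\label{s:pieces}

For a prime power~$s$, the simplex codes prove Theorem~\ref{th:main}. From now on, $s$ is odd and is not a prime power, and $p$ denotes a prime divisor of~$s$.

Let $G=\langle g\rangle$ be a multiplicative cyclic group of order~$s$, and put
$$R=\ZZ[G]\Big/\Big(\sum_{x\in G}x\Big).$$
Any $s-1$ elements of~$G$ form a $\ZZ$-basis of~$R$. The letter $\sigma$ always denotes a nontrivial character of~$G$; these characters separate the elements of~$R$.

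For a finite additive group~$A$, we regard the elements of $R[A]$ as functions $A\to R$. The basis elements are denoted by $[a]$, with $[0]=1$, and $\Sigma_A=\sum_{a\in A}[a]$. The \emph{sum} of an element is the sum of its values. The involution~$*$ inverts the elements of $G$ and of~$A$; on matrices, it also transposes. An element is \emph{flat} if its values lie in $G\cup\{0\}$. An identity in $R[A]$ can be checked at the pairs $(\sigma,\xi)$, where $\xi$ is a character of~$A$, and there $*$ becomes complex conjugation. In particular, for a square matrix, $MM^*=\gamma I$ implies $M^*M=\gamma I$.

A \emph{piece} on a finite set~$\Omega$ is a function $u:\Omega\to G\cup\{0\}$. It is \emph{full} if it has no zeros. We put $\langle u,v\rangle=\sum_z u(z)v(z)^*\in R$. A family of pieces \emph{spans} a subspace of $\CC^\Omega$ if the functions $\sigma\circ u$, taken over all $\sigma$ and all $u$ in the family, form an orthogonal basis of it. By $A_\Omega$, we denote the space of complex functions on $\Omega$ with zero sum.

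\begin{lemma}\label{l:code}
If $|\Omega|=s^d$, $d\ge2$, and $A_\Omega$ is spanned by full pieces $u_1,\ldots,u_m$, then the words $(u_1(z),\ldots,u_m(z))$, $z\in\Omega$, form a code as in Theorem~\ref{th:main}.
\end{lemma}
\begin{proof}
We have $1+m(s-1)=s^d$. Orthogonality shows that every pair $(u_i,u_j)$, $i\ne j$, is uniformly distributed on~$G^2$. The square matrix with columns $1$ and $\sigma\circ u_i$ has orthogonal columns of equal norm, hence orthogonal rows. So, if two distinct words agree in $k$ positions, then $1+sk-m=0$, which gives $m-k=s^{d-1}$.
\end{proof}

A \emph{weighing matrix} of weight~$w$ is a square matrix~$M$ with entries in $G\cup\{0\}$ and $MM^*=wI$ over~$R$. If it has no zeros, it is a \emph{generalized Hadamard matrix}. Let $u_a$ be orthogonal pieces with supports of equal size, indexed by the rows of~$M$. Assume that, for every column~$b$, the pieces with $M_{ab}\ne0$ have disjoint supports. Then the sums
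\begin{equation}\label{eq:mix}
\sum_a M_{ab}u_a
\end{equation}
are again orthogonal pieces, and for every~$\sigma$ their images generate the same complex space as the functions $\sigma\circ u_a$.

\section{Constructions}\label{s:constr}

\subsection{Weighing matrices from partitions of a projective space}

Our first matrices have very few zeros.

\begin{proposition}\label{p:proj}
There are powers $W_p$ of the primes $p\mid s$ such that $W=\prod_pW_p$ is a power of~$s$ and, for every~$p$, weighing matrices of weight~$W_p$ exist
\begin{itemize}
\item[\rm(a)] in two orders that are less than $\frac{s}{s-1}W_p$ and whose greatest common divisor is a power of~$p$;
\item[\rm(b)] in an order of the form $2^ap^b$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $k$ be a large multiple of $\varphi(s)$, the same for all~$p$. If $p^e$ is the exact power of $p$ in~$s$, put $Q=p^{ek}$ and $W_p=Q^{2s}$. The implied constants below depend only on~$s$.

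Let $P=(0:\cdots:0:1)\in\PG(s,Q)$. We first partition the other points of $\PG(s,Q)$ into $Q^{s-1}+O(Q^{s-2})$ collinear \emph{classes} whose sizes are divisible by~$s$. Project from~$P$ onto $B=\PG(s-1,Q)$; every fibre has $Q$ points. Since $Q\equiv1\bmod s/p^e$, we have $s\mid Q|B|$. Let $\rho$ be the residue of~$Q$ modulo~$s$, and fix $Z\subset\FF_Q$ with $|Z|=\rho$.

Normalizing the first nonzero coordinate splits $B$ into affine spaces $\FF_Q^j$, $j<s$. By considering the first coordinate outside~$Z$, we partition $\FF_Q^j\setminus Z^j$ into axis-parallel sets of size $Q-\rho$. Thus all of~$B$, except a set $B_0$ of bounded size, is partitioned into $O(Q^{s-2})$ collinear sets. Lift each of them to $\rho$ classes by appending a constant last coordinate from~$Z$.

We have $s\mid\rho|B_0|$. Also, the difference of the indicators of two points is a difference of the indicators of two collinear $s$-sets. Hence there is a bounded list of collinear $s$-subsets of~$B$ that covers, modulo~$s$, each point of $B_0$ exactly $\rho$ times and every other point $0$ times. Lift these sets one by one to classes avoiding the points already used. This is possible because a set has $Q^2$ collinear lifts, and each of the boundedly many used points above it forbids $Q$ of them. What remains of each fibre has size divisible by~$s$, and we take it as one more class.

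By splitting classes, we can make their number $N-1$ equal to any integer from the value just obtained up to $Q|B|/s$.

Now identify the points~$z$ of $\PG(s,Q)$ with the hyperplanes $H_z$ of $V=\FF_Q^{s+1}$. Label the points by elements $g_z\in G$ so that each class contains every label equally often. Put
$$f_0=\Sigma_{H_P},\qquad f_C=\sum_{z\in C}g_z\Sigma_{H_z}\quad\mbox{for each class }C.$$
The hyperplanes of a class pairwise meet in one subspace, on which $f_C$ vanishes in~$R$. So $f_C$ is flat. A nontrivial character of $V$ is trivial on exactly one~$H_z$, and the trivial character annihilates every~$f_C$. Hence, at each pair $(\sigma,\xi)$, exactly one of our $N$ elements is nonzero, and it has modulus~$Q^s$.

Arrange these elements in a circulant matrix of order~$N$ and pass to the regular representation of~$V$. The result is a weighing matrix of order $NQ^{s+1}$ and weight~$W_p$. Two consecutive values $N=Q^{s-1}+O(Q^{s-2})$ give~(a), and a power of~$2$ gives~(b).
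\end{proof}

\subsection{Sums of autocorrelations}

\begin{lemma}\label{l:diff}
Let $A$ be an abelian group with $|A|\ge5$, and let $\mu\in\ZZ[A]$ have zero sum and $\mu(0)=0$. Then $|A|\mu$ is an integer combination of elements $([x]-[x'])([y]-[y'])^*$ with $x,x',y,y'$ distinct.
\end{lemma}
\begin{proof}
Let $\theta:A\setminus\{0\}\to\QQ/\ZZ$ annihilate these elements. This means that $D(a)=\theta(t+a)-\theta(t)$ does not depend on $t\notin\{0,-a\}$. Choosing $t\notin\{0,-a,-a-b\}$ gives $D(a+b)=D(a)+D(b)$. So $|A|\theta$ is constant, and $\theta$ annihilates $|A|\mu$. The claim follows by duality.
\end{proof}

In the next two proofs, we use the following fact: if $z+\varepsilon\Delta+\varepsilon'\Delta'$ belongs to a family for all $\varepsilon,\varepsilon'\in\{0,1\}$, then
\begin{equation}\label{eq:polar}
\Delta\Delta'^*+\Delta'\Delta^*
\end{equation}
is an alternating sum of four autocorrelations $ff^*$ of members of the family.

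\begin{lemma}\label{l:zero}
Let $V$ be the additive group of a field of odd order $q\ge2s+2$. Let $\gamma\in R[V]$ have zero sum, with $\gamma^*=\gamma$ and $\gamma(0)\in s\ZZ$. Then, for all large multiples~$t$ of~$s$, the element $q\big(\gamma+t(q-\Sigma_V)\big)$ is a sum of elements $zz^*$ with $z$ flat and of zero sum.
\end{lemma}
\begin{proof}
Let $L$ be the additive group generated by these $zz^*$. We first show that $q\gamma\in L$. Some $z$ has exactly $s$ nonzero values, so we may assume $\gamma(0)=0$. Then $\gamma=\eta+\eta^*$ with $\eta(0)=0$, and the sum $\kappa$ of~$\eta$ satisfies $\kappa^*=-\kappa$.

Lift $\kappa$ to the element of $\ZZ[G]$ with zero coefficient at the identity. This lift is also skew, so $\kappa=y-y^*$ for some~$y$, because $s$ is odd. Subtracting $y[v]-y^*[-v]$ from~$\eta$, for some $v\ne0$, we may assume $\kappa=0$.

By Lemma~\ref{l:diff}, $q\eta$ is an integer combination of products $\Delta\Delta'^*$ with $\Delta=g^i([x]-[x'])$ and $\Delta'=[y]-[y']$. Each of $\Delta$, $\Delta'$ is the difference of two flat zero-sum elements supported within $s+1$ points, and the two point sets can be chosen disjoint. Now \eqref{eq:polar} gives $q\gamma\in L$.

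The sum of $zz^*$ over all flat zero-sum~$z$ is invariant under multiplication of $V$ by nonzero scalars. It has zero sum and a positive integer value at~$0$. Hence it equals $t_0(q-\Sigma_V)$ for a positive integer~$t_0$. Apply the first part to the finitely many elements $\gamma+t(q-\Sigma_V)$ with $s\mid t$ and $0\le t<st_0$. Adding a large multiple of the complete sum makes all coefficients nonnegative.
\end{proof}

\begin{lemma}\label{l:perm}
Let $K=\ZZ_s$. For all large multiples~$t$ of~$s^2$, the element $t(s-\Sigma_K)$ is a sum of elements $\pi\pi^*$, where $\pi:K\to G$ is a bijection.
\end{lemma}
\begin{proof}
Put $r=(s-1)/2$ and $\pi_\pm(z)=g^{\pm z}$. In $R[K]$, we have
\begin{gather*}
r(\pi_+\pi_+^*+\pi_-\pi_-^*)-s(s-\Sigma_K)=s(\Xi+\Xi^*),\\
\Xi=\sum_{z=1}^{r}\Big(r(g^z+g^{-z})-\sum_{x\in G\setminus\{1\}}x\Big)[z].
\end{gather*}
As an integer array on $(G\setminus\{1\})\times(K\setminus\{0\})$, the element $\Xi$ has zero row and column sums. Apply Lemma~\ref{l:diff} in $G$ and in~$K$. It shows that $s^2\Xi$ is an integer combination of products $\Delta\Delta'^*$, where
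$$\Delta=(x-x')([a]-[a']),\qquad \Delta'=(y-y')([b]-[b']),$$
the elements $x,x',y,y'\in G$ are distinct, and so are $a,a',b,b'\in K$. Such $\Delta$ and $\Delta'$ are the changes made in a suitable bijection by two disjoint transpositions. By~\eqref{eq:polar}, $s^2(s-\Sigma_K)$ is an integer combination of the $\pi\pi^*$.

The sum of $\pi\pi^*$ over all bijections is a positive integer multiple of $s-\Sigma_K$, and we finish as in Lemma~\ref{l:zero}.
\end{proof}

\subsection{An addition lemma}

Fix $p$, and let $K$ be trivial or $\ZZ_s$. Let $A$ be the product of~$K$ with an abelian $p$-group. We call $\gamma\in\QQ\otimes R[A]$ \emph{realizable} over~$A$ if, for some~$j$,
$$MM^*=W_p^j\gamma I,$$
where $M$ has order of the form $2^ap^b$ and every entry of $M$ is flat and is supported on a union of cosets of~$K$. By Proposition~\ref{p:proj}(b), Kronecker multiplication increases~$j$ at will. So factors $W_p^{\pm1}$ do not affect realizability.

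For two realizable elements $\alpha$ and $\beta$, we can therefore use the same~$j$. Replacing their matrices $M$, $M'$ by $M\otimes I$, $I\otimes M'$, we obtain matrices $E$, $F$ such that $E$ and $E^*$ commute with $F$ and $F^*$. We use this notation below and suppress the factor~$W_p^j$. The following rules hold for every abelian $p$-group~$V$.
\begin{itemize}
\item[(R1)] If $\gamma\in R[A]$ is realizable over $A\times V$, then it is realizable over~$A$. (Use the regular representation of~$V$.)
\item[(R2)] If $\alpha$ is realizable over~$A$ and $u\in R[V]$ is flat, then $\alpha uu^*$ is realizable over $A\times V$.
\item[(R3)] If $\alpha$, $\beta$ are realizable and $\alpha\beta=0$, then $\alpha+\beta$ is realizable. (Use $\big(\begin{smallmatrix}E&F\\F^*&E^*\end{smallmatrix}\big)$.)
\end{itemize}

\begin{lemma}\label{l:gauss}
Let $q>1$ be a power of~$W_p$, let $k$ be odd, and put $V=\FF_q$, $V'=\FF_q^k$, $e=\Sigma_V/q$, $e'=\Sigma_{V'}/q^k$. If $\alpha$ and $\beta$ are realizable over $K\times V$ and $\beta e=0$, then
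$$(\alpha+\beta)(1-e)+q^k\alpha ee'$$
is realizable over $K\times V\times V'$. If also $\alpha e=0$, then $\alpha+\beta$ is realizable over $K\times V$.
\end{lemma}
\begin{proof}
The conic $x^2+y^2=1$ has at most $q+1$ points, so $1-y^2$ is a nonsquare for some $y\in\FF_q$. Put $(y_1,y_2,y_3,y_4)=(1+y,1,1,1-y)$ and
$$c_i=\sum_{z\in V'}\big[\big((z\cdot z)/y_i,\ z\big)\big]\in\ZZ[V\times V'],\qquad
M=\begin{pmatrix}Ec_1&Fc_2\\F^*c_3&E^*c_4\end{pmatrix}.$$
The entries of~$M$ are flat. Write the characters of $V\times V'$ as $(x,z)\mapsto\psi(\xi x+\eta\cdot z)$, with $\psi$ a fixed nontrivial additive character of~$\FF_q$. For $\xi\ne0$, the value of $c_i$ is
$$\chi(\xi y_i)\,\mathfrak g^k\,\psi\big(-y_i(\eta\cdot\eta)/(4\xi)\big),$$
where $\chi$ is the quadratic character and the Gauss sum $\mathfrak g$ has modulus~$\sqrt q$. Since $y_1-y_3=y_2-y_4$ and $\chi(y_1y_3)=-\chi(y_2y_4)$, we get $c_1c_3^*+c_2c_4^*=0$ and $MM^*=q^k(\alpha+\beta)I$ at these characters.

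For $\xi=0$, the matrix $F$ vanishes, and $c_i$ equals $q^k$ if $\eta=0$ and $0$ otherwise. This proves the first claim, and the second follows by~(R1).
\end{proof}

\begin{lemma}\label{l:add}
If $\alpha,\beta\in R[K]$ are realizable, then so is $s^2(\alpha+\beta)$.
\end{lemma}
\begin{proof}
Every element of~$R$ is a sum of elements of~$G$. So, on an elementary abelian group $V_0$ whose order is a large power of~$W_p$, there are flat elements $a$ and $b$ with sums $g\sum_{i=0}^{s-1}ig^{2i}$ and $g-g^{-1}$. The product of these sums is~$s$, and the sum of $b^*$ is minus that of~$b$. On $V=V_0^4$, define
$$u_1(z)=a(z_1)b(z_2),\qquad u_2(z)=a(z_3)b(z_4),\qquad u_3(z)=a(z_3)b^*(z_4).$$
Their sums are $x$, $x$, $-x$, where $x=s|V_0|^2$. We have $u_3u_3^*=u_2u_2^*$. Identify $V$ with $\FF_q$, and use the notation of Lemma~\ref{l:gauss}.

The elements $u_1$ and $u_2$ are invariant under complementary subgroups of~$V$, so $u_2u_1^*=x^2e$. Similarly, $u_1u_3^*=-x^2e$. Therefore the matrix
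$$\begin{pmatrix}Eu_1&Fu_2\\F^*u_3&E^*u_1\end{pmatrix}$$
realizes $\alpha'=\alpha u_1u_1^*+\beta u_2u_2^*$, and $\alpha'e=x^2(\alpha+\beta)e$.

Take $k$ odd and large. For $i=1,2$, put $\rho_i=(q^kx^2-u_iu_i^*)(1-e)$. Then
$$q\rho_i=\gamma_i+q^kx^2(q-\Sigma_V),\qquad\gamma_i=x^2\Sigma_V-qu_iu_i^*.$$
The support of $u_i$ has size congruent to $x$ modulo~$s$, so $\gamma_i(0)\in s\ZZ$. By Lemma~\ref{l:zero}, $q^2\rho_i$ is a sum of autocorrelations of flat zero-sum elements. By (R2) and the last claim of Lemma~\ref{l:gauss}, the element $\beta'=\alpha\rho_1+\beta\rho_2$ is realizable, and $\beta'e=0$. Apply Lemma~\ref{l:gauss} to $\alpha'$ and $\beta'$, and discard a power of~$W_p$. We find that
\begin{equation}\label{eq:first}
s^2(\alpha+\beta)(1-e+ee')
\end{equation}
is realizable.

Next apply Lemma~\ref{l:zero} to~$V'$, with $\gamma=0$ and $t=s^2W_p^j$ for large~$j$. In the same way as for $\beta'$, it follows that $s^2(\alpha+\beta)(1-e')$ is realizable over $K\times V'$. By (R2) with $u=\Sigma_V$, the element $s^2(\alpha+\beta)e(1-e')$ is realizable as well. Its product with~\eqref{eq:first} is zero, and its sum with~\eqref{eq:first} is $s^2(\alpha+\beta)$. Rules (R3) and (R1) finish the proof.
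\end{proof}

\begin{proposition}\label{p:gates}
For every $p$, there is a number $\omega_p=s^\ell W_p^m$, with $\ell\ge2$ and $m\ge0$, for which the following matrices exist in orders of the form $2^ap^b$:
\begin{itemize}
\item[\rm(a)] weighing matrices of weights $\omega_p$ and $\omega_p/s$;
\item[\rm(b)] a matrix $S$ over $R[K]$, $K=\ZZ_s$, whose entries are zeros or functions $K\to G$, with $SS^*=\omega_p(s-\Sigma_K)I$.
\end{itemize}
\end{proposition}
\begin{proof}
Zero is realizable. So, by Lemma~\ref{l:add}, any finite sum of realizable elements of $R[K]$ becomes realizable after multiplication by any large power of~$s^2$. For trivial~$K$, take sums of ones. For $K=\ZZ_s$, use Lemma~\ref{l:perm}. Thus $s^\ell$ and $s^\ell(s-\Sigma_K)$, respectively, are realizable for all large~$\ell$.
\end{proof}

We fix these matrices and those of Proposition~\ref{p:proj}(a).

\section{Switchings}\label{s:switch}

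\subsection{Three switchings}

Let $X$ be a set whose size is a power of~$s$, and let $i_0=s^\Lambda$ divide~$|X|$. We consider pieces on a set~$\Omega$ that is mapped onto $X$ with fibres of equal size~$\nu$. All supports will be preimages of subsets of~$X$, and we identify them with these subsets.

Let $\cI$ be the set of divisors of~$i_0$ of the form $s^\ell\prod_pW_p^{m_p}$ with $\ell\ge1$ and $m_p\ge0$. For $i\in\cI$, there are two kinds of \emph{items} of \emph{index}~$i$:
\begin{itemize}
\item a piece whose support has size $|X|/i$;
\item a \emph{simplex}, that is, $s$ pieces $v_t$, $t\in\ZZ_s$, with a common support of size $(s-1)|X|/i$ and with $\langle v_t,v_{t'}\rangle=-\nu|X|/i$ for $t\ne t'$.
\end{itemize}
Full pieces are items of index~$1$. For each~$\sigma$, a piece generates a space of dimension~$1$, and a simplex generates one of dimension $s-1$.

We work with families of mutually orthogonal items and change them by the following \emph{switchings}. In each of them, the inputs have pairwise disjoint supports.
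\begin{itemize}
\item[(W)] Take one of the fixed weighing matrices, of order~$v$ and weight~$w$. Using~\eqref{eq:mix}, replace $v$ items of the same kind and of index~$iw$ by $v$ such items of index~$i$. For simplices, apply \eqref{eq:mix} separately for each~$t$.
\item[(S)] Take the matrix $S$ for some $p$, of order~$v$. Replace $vs$ pieces $u_{a,k}$, $k\in\ZZ_s$, of index $i\omega_p$ by the $v$ pieces $\sum_ku_{a,k}$ of index $i\omega_p/s$ and the $v$ simplices
$$\Big(\sum_{a,k}S_{ab}(k-t)\,u_{a,k}\Big)_{t\in\ZZ_s}$$
of index~$i$, one for each column~$b$.
\item[(M)] Replace a piece $u$ and a simplex $(v_t)$ of the same index~$i$ by the $s$ pieces $u+v_t$, provided that $i/s\in\cI\cup\{1\}$.
\end{itemize}
In (S), every row and column of $S$ has $(s-1)\omega_p/s$ nonzero entries. Every entry has zero sum, since $s-\Sigma_K$ vanishes at the trivial character. It follows that the outputs of each switching are mutually orthogonal items. By a dimension count, they generate the same space as the inputs for each~$\sigma$.

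We allow (W) and (S) only for $i\in\cI$, and only if the inputs leave a point of~$X$ uncovered. For the matrices of weight~$W_p$, there is always room for this, by Proposition~\ref{p:proj}(a). For the other matrices, there is room once $i$ exceeds a constant depending on~$s$.

The \emph{inventory} of a family is the formal sum of a symbol $x_E$ for each piece with support~$E$ and a symbol $y_F$ for each simplex with support~$F$. The effect of a switching on the inventory depends only on the supports of its inputs. An inventory is \emph{completable} if some sequence of switchings turns it into a multiple of~$x_X$. Pieces of index~$i_0$ are called \emph{source pieces}, and $U$ is the inventory containing each possible support of a source piece once.

\subsection{Completing an inventory}

The \emph{type} of an item is its kind together with its index; we write $x(i)$ and $y(i)$ for the types. Consider the rational vector space generated by the types, with $x(i_0)$ and $x(1)$ set to zero. Let $\cC$ be the cone in this space generated by the vectors (outputs)${}-{}$(inputs) of all switchings. A switching is \emph{legal} if the types of its inputs belong to~$\cC$.

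Let $\cQ$ be the free abelian group on all symbols $x_E$ and $y_F$, modulo $x_X$ and the relations (outputs)${}={}$(inputs) of all legal switchings.

\begin{lemma}\label{l:cone}
For every bound~$B$, the following holds if $\Lambda$ is large. All types of index at most~$B$ belong to~$\cC$. There is a positive integer $k_0$ such that $k_0U$ is completable. Moreover, if an inventory $J$ is zero in~$\cQ$, then $J+kk_0U$ is completable for all large~$k$.
\end{lemma}
\begin{proof}
Write $W=s^{\lambda_0}$; we may assume $B\ge W$. Fix $p$, and put $\omega=\omega_p$. We begin with an observation.
\begin{itemize}
\item[$(*)$] If $i,i'\in\cI$ and $i/i'=s^\ell\prod_{p'}W_{p'}^{m_{p'}}$, with all $m_{p'}\ge0$ and $\ell$ large in terms of~$s$, then $x(i')-x(i)$ and $y(i')-y(i)$ belong to~$\cC$.
\end{itemize}
Indeed, choose $0\le r<\lambda_0$ with $\lambda_0\mid\ell+r$. Dividing $i/i'$ by $\omega^{\lambda_0-r}(\omega/s)^r$ leaves a large product of numbers~$W_{p'}$. So we can descend from $i$ to~$i'$ by switchings (W), using the weights $\omega$ and $\omega/s$ first, while there is room. In particular, if $\Lambda$ is large, then $x(i)\in\cC$ for all $i$ up to any prescribed bound.

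Let $i\le B$, and let $j=is^L$ for a large constant~$L$. Apply (S) to pieces of index $j\omega$, and then apply it again to the resulting pieces of index $j\omega/s$. This gives
$$s\,y(j)+y(j/s)+x(j\omega/s^2)\in\cC.$$
By $(*)$, we get $(s+1)y(i)+x(s)\in\cC$. The switching (M) of index $s$ gives $-x(s)-y(s)\in\cC$. Taking $i=s$, we conclude that $-x(s)\in\cC$. Hence $y(i)\in\cC$ for all $i\le B$, and also $-y(s)\in\cC$.

Using (M) and induction on~$\ell$, we obtain $-x(s^\ell),-y(s^\ell)\in\cC$ for $1\le\ell\le\lambda_0$. Every index in~$\cI$ can be reduced to one of these by switchings of weights~$W_{p'}$. So the negative of every type belongs to~$\cC$.

It follows that, for each legal switching, (inputs)${}-{}$(outputs) belongs to~$\cC$. Thus some nonnegative combination of switchings contains every legal one and has zero net effect on each type other than $x(i_0)$ and $x(1)$. Clear denominators and sum over all permutations of~$X$. We get a multiset of switchings that contains every legal switching and whose net effect is to replace $k_0U$ by full pieces, for some $k_0>0$.

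If $J=0$ in~$\cQ$, then an integer combination of legal switchings turns $J$ into a multiple of~$x_X$. Adding $k$ copies of the multiset above makes all its coefficients nonnegative, provided that $k$ is large. In each switching, all inputs have the same index and all outputs have smaller indices. So the switchings can be carried out in the order of decreasing input index.
\end{proof}

\subsection{Relations}

Let $\theta:\cQ\to\QQ/\ZZ$ be a homomorphism, and fix $z_0\in X$. We say that $\theta$ is \emph{affine} on a type if its value on the symbol with support~$E$ is
$$c+\mu(E),\qquad\mbox{where }\mu(E)=\sum_{z\in E}\mu(z),\quad\mu(z_0)=0.$$
We call $c$ the \emph{constant} and $\mu$ the \emph{slope}. Such a representation exists if and only if the increment of~$\theta$ on replacing a point $z\in E$ by a point $z'\notin E$ depends only on $(z,z')$. We denote the constants of $x(i)$ and $y(i)$ by $c_i$ and~$c_i'$.

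\begin{lemma}\label{l:affine}
Let $\Lambda$ be large.
\begin{itemize}
\item[\rm(i)] Every $\theta$ is affine on $x(s^2)$, and $s\theta$ is affine on $x(s)$.
\item[\rm(ii)] If $\theta$ is affine on the output type of a legal switching {\rm(W)}, then it is affine on the input type, with $w$ times the slope. The difference of the two constants is annihilated by~$v$.
\item[\rm(iii)] If $\theta$ is affine on the output type $x(i/s)$ of a legal switching {\rm(M)} with $i>s$, then it is affine on $x(i)$ and $y(i)$, with $s$ times the slope, and $c_i+c_i'=sc_{i/s}$.
\item[\rm(iv)] If $\theta$ is affine on $x(s)$ with slope~$\mu$, then it is affine on $y(s)$ with slope~$\mu$, and $\mu(X)=-c_s-c_s'$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $z\in E\subset D$ and $z'\notin D$, where $E$ and $D$ are supports of pieces of indices $s^2$ and~$s$. The relation $sx_D=x_E+y_{D\setminus E}$ shows that $s\theta(x_D)$ and $\theta(x_E)$ have the same increment on replacing $z$ by~$z'$. For fixed $z$ and $z'$, the inclusion graph between such sets $E$ and $D$ is connected. So the increment depends only on $(z,z')$.

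(ii), (iii) Replace one point of one input by an uncovered point. This changes $w$ outputs in (W) and $s$ outputs in (M), which determines the increments. In the original relation, the slope terms then cancel, leaving the stated relations between the constants.

(iv) This follows from $y_F=-x_{X\setminus F}$.
\end{proof}

A \emph{partition of index~$i$} is an inventory of $i$ pieces of index~$i$ whose supports partition~$X$.

\begin{lemma}\label{l:rel}
Fix $\lambda\ge2$, and let $\Lambda$ be large.
\begin{itemize}
\item[\rm(a)] Assume that $i_0$ is a power of~$W$. If an inventory of source pieces covers all points of $X$ equally often, then its order in~$\cQ$ divides a power of~$s$.
\item[\rm(b)] There is a power of $2$ that annihilates $\theta(\Pi)$ whenever $\theta$ is affine on $x(s)$ and $\Pi$ is a partition of index $s^\ell$, $1\le\ell<\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
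Let $\theta$ be affine on $x(s)$ with slope~$\mu$. By Lemmas~\ref{l:cone} and~\ref{l:affine}, it is affine on both types of any bounded index~$i$, with slope $(i/s)\mu$. The same holds for the types $x(i)$ reached from the source by switchings of weights $W_p$ when $i_0$ is a power of~$W$. By Proposition~\ref{p:proj}(a), each legal switching of weight~$W_p$ shows that
\begin{equation}\label{eq:Wp}
c_{iW_p}-c_i,\quad\mbox{or}\quad c'_{iW_p}-c'_i,\quad\mbox{is annihilated by a fixed power of }p.
\end{equation}
If $\Pi$ consists of pieces of index~$i$ and covers every point $r$ times, then
\begin{equation}\label{eq:reg}
\theta(\Pi)=r\big(ic_i+(i/s)\mu(X)\big).
\end{equation}

(a) By Lemma~\ref{l:affine}(i), after multiplying $\theta$ by $s$ we may assume that it is affine on $x(s)$. Write $\equiv$ for equality after multiplication by a fixed power of~$s$. By~\eqref{eq:Wp} and Lemma~\ref{l:affine},
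$$c_{i_0}\equiv c_W,\qquad -\mu(X)=c_s+c_s'\equiv c_{sW}+c'_{sW}=sc_W.$$
So \eqref{eq:reg} gives $\theta(\Pi)\equiv0$ for $i=i_0$. Since $\theta$ was arbitrary, (a) follows.

(b) Fix $p$, put $\omega=\omega_p$, and now write $\equiv$ for equality after multiplication by a fixed number $2^ap^b$. For $1\le\ell<\lambda$, take $j=s^\ell W_p^m$, where $m$ is a constant large enough to leave room for the switchings of Proposition~\ref{p:gates}. The switchings of weights $\omega$ and $\omega/s$ give
$$c_j\equiv c_{j\omega}\equiv c_{sj},\qquad c_{j\omega/s}\equiv c_j.$$
By~\eqref{eq:Wp}, the constants $c_{s^\ell}$, $1\le\ell\le\lambda$, are therefore all congruent to one value~$c$.

Consider (S) with inputs of index $j\omega$. Each input lies in one output piece and in $(s-1)\omega/s$ output simplices. The slope terms cancel, because
$$\frac{j\omega}{s}=\frac{j\omega}{s^2}+\frac{(s-1)\omega}{s}\cdot\frac js.$$
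Hence $c_j'\equiv sc_{j\omega}-c_{j\omega/s}\equiv(s-1)c$. Taking $\ell=1$ gives $c_s'\equiv(s-1)c$, and so $\mu(X)\equiv-sc$. Now \eqref{eq:reg} gives $\theta(\Pi)\equiv0$.

This holds for two distinct primes~$p$, because $s$ is not a prime power. So a power of $2$ annihilates $\theta(\Pi)$.
\end{proof}

\section{Generalized Hadamard matrices}\label{s:GH}

A weighing matrix is \emph{resolvable}, with $n$ \emph{parts} and \emph{multiplicity}~$T$, if its rows are divided into $n$ parts of size~$T$ so that each column has exactly one nonzero entry in each part. Suppose that each of $n$ disjoint sets of equal size is the support of $T$ pieces, and that all these pieces are orthogonal. Then, by~\eqref{eq:mix}, such a matrix replaces them by $nT$ pieces supported on the union of the sets.

\begin{proposition}\label{p:GH}
\begin{itemize}
\item[\rm(a)] For every large~$\ell$, there is a resolvable matrix with $s^\ell$ parts.
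\item[\rm(b)] For every large $j$, there is a resolvable matrix with $W^j$ parts whose multiplicity is any given sufficiently large power of~$s$.
\item[\rm(c)] There is a generalized Hadamard matrix over~$G$ of order $s^\lambda$ for some $\lambda\ge1$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $i_0=|X|$, so that $U$ is the partition into points. The inventory $TU$ is realized by the $T$ coordinate functions on each fibre of $X\times G^T\to X$. If $TU$ is completable, then the coefficients expressing the final full pieces through the initial ones form a resolvable matrix with $|X|$ parts and multiplicity~$T$. So (a) follows from Lemma~\ref{l:cone}.

If $|X|=W^j$, then $s^bU=0$ in~$\cQ$ for some~$b$, by Lemma~\ref{l:rel}(a). Apply Lemma~\ref{l:cone} to the inventories $ts^bU$ with $0\le t<k_0$. We see that $TU$ is completable for all large multiples $T$ of~$s^b$. This proves~(b).

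(c) All members of a simplex are built from the same set of initial pieces, and full pieces arise only from~(M). Thus the columns of a matrix from (b) fall into classes of size $s$ with identical supports. Let $M_0$ be the transpose of one such matrix. Its order and its weight $w_0$ are powers of~$s$, and its \emph{rows} fall into such classes.

Take a new set $X$ of size $(w_0/s)i_0$, where $i_0$ is a large power of~$W$. Start with $T$ pieces over each point of $X\times\ZZ_s$. Group them into \emph{bundles}: the $a$-th bundle at $x\in X$ consists of the $a$-th pieces over the $s$ points $(x,t)$. Assign bundles at distinct points of~$X$ to the row classes of~$M_0$, and apply~\eqref{eq:mix}. The results are source pieces on~$X$, each built from whole bundles.

Using all cyclic shifts of one assignment consumes a power of $s$ bundles at each point. It produces an inventory to which Lemma~\ref{l:rel}(a) applies. Using all assignments consumes equally many bundles at each point and produces a multiple of~$U$. As in~(b), Lemma~\ref{l:cone} now lets us complete the pieces whenever $T$ is a large power of~$s$. We obtain a resolvable matrix~$M_1$, with parts indexed by $X\times\ZZ_s$, in which the $s$ rows of each bundle have the same support.

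Choose for $T$ a power of~$W$ so large that (b) gives a resolvable matrix~$M_2$ with $T$ parts, of multiplicity $s^r$ say. Regard the rows of the $r$-th Kronecker power of~$M_1$ as pieces on its set of columns. For each $x\in X^r$, the rows belonging to~$x$ have $T^r$ distinct supports. These supports have equal size and partition the set of columns, and each of them carries $s^r$ rows.

Merge the supports $T$ at a time by means of~$M_2$. The number of pieces on each support remains a multiple of~$s^r$, so we can repeat this $r$ times. All rows become full and remain orthogonal. Their number is a power of~$s$, which proves~(c).
\end{proof}

\section{Codes with simplex parameters}\label{s:proof}

Fix the order $h=s^\lambda$ of a generalized Hadamard matrix. By taking a Kronecker square, we may assume that $\lambda\ge2$ and $h\equiv1\bmod4$. Every power of $h$ is then such an order. Let $n$ be a large power of~$h$, and use Section~\ref{s:switch} with $|X|=i_0=n$.

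For a function $f:X\to G^\lambda$ with equal fibres, let the \emph{tower} $\tau_f$ be the sum of the $\lambda-1$ partitions of $X$ given by the first $\ell$ coordinates of~$f$, $1\le\ell<\lambda$. Let $\cD$ be the subgroup of $\cQ$ generated by the differences of towers.

\begin{lemma}\label{l:tower}
We have $s\cD=0$, and there is an $a$ such that $2^a\tau_f\in\cD$ for all~$f$.
\end{lemma}
\begin{proof}
Let $\theta:\cQ\to\QQ/\ZZ$. By Lemma~\ref{l:affine}, $\theta$ is affine on $x(s^\ell)$ for $2\le\ell<\lambda$, and $s\theta$ is affine on $x(s)$. An affine function is constant on partitions of a given index. So $s\theta$ vanishes on~$\cD$.

If $\theta$ itself vanishes on~$\cD$, then it is also constant on the partitions of index~$s$. Let $D\ni z$ and $D'\ni z'$ be disjoint parts of such a partition. Exchanging $z$ and $z'$ shows that the increment of $\theta(x_D)$ on replacing $z$ by~$z'$ is opposite to the increment of $\theta(x_{D'})$ on replacing $z'$ by~$z$. Two choices of~$D$ that differ in one point admit a common~$D'$, since $s\ge3$. So the increment depends only on $(z,z')$, and $\theta$ is affine on $x(s)$. By Lemma~\ref{l:rel}(b), a fixed power of $2$ annihilates $\theta(\tau_f)$. Both claims follow by duality.
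\end{proof}

In particular, $s\tau_f$ has order a power of~$2$.

The sets $\Omega$ below are products of copies of~$X$ and other sets whose sizes are powers of~$h$. Some of the factors~$X$ are called \emph{bases}, and supports are measured by projection to a base. When a factor is adjoined to~$\Omega$, the existing pieces are extended as constants in the new coordinate. Full pieces are omitted from inventories.

\begin{lemma}\label{l:span}
\begin{itemize}
\item[\rm(i)] For each base of $\Omega$ and each~$f$, the space $A_\Omega$ is spanned by pieces with inventory $m\tau_f$, where $m=(|\Omega|-1)/(h-1)\equiv1\bmod s$.
\item[\rm(ii)] If $L\subset\CC^\Omega$ is spanned by pieces with inventory~$J$, then $L\otimes\CC^X$ and $L\otimes A_X$ are spanned by pieces with inventories $nJ$ and $(n-1)J$, on the same base.
\item[\rm(iii)] Let $|Y|=h^r$ and $h^{b+1}\le|\Omega|$. For each $0\le\ell<\lambda$, choose a partition of~$\Omega$ into $s^\ell h^b$ equal parts. Then $\CC^\Omega\otimes A_Y$ is spanned by pieces whose supports are the parts of these partitions, each taken $|\Omega|h^{-b}(1+h+\cdots+h^{r-1})$ times.
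\end{itemize}
\end{lemma}
\begin{proof}
(i) Identify $\Omega$ with a power of~$G$ so that the first $\lambda$ coordinates are given by~$f$. A piece of \emph{level}~$\ell$ is the $(\ell+1)$-st coordinate restricted to a set on which the first $\ell$ coordinates are fixed. The pieces of all levels span~$A_\Omega$. For $0\le\ell<\lambda$, the support of a piece of level~$\ell$ is partitioned by the supports of $h^j$ pieces of level $\ell+\lambda j$. Merge the latter by a generalized Hadamard matrix.

(ii) Multiply the pieces by the rows of a generalized Hadamard matrix of order~$n$ whose first row is all ones. For $L\otimes A_X$, omit the first row.

(iii) Over each point of~$\Omega$, take the pieces of all levels on~$Y$. Over each part of the $\ell$-th partition, there are $|\Omega|h^{j-b}$ pieces of level $\ell+\lambda j$. Merge them as in~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
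We enlarge $\Omega$ step by step, always keeping a family of pieces that spans~$A_\Omega$. Every piece that is not full is assigned to a base. Start with $\Omega=X$ and Lemma~\ref{l:span}(i).

\emph{Step 1: making all inventories $2$-torsion.} The initial inventory is a multiple of a tower. The group $\cD$ has odd exponent, so, by Lemma~\ref{l:tower}, adding a suitable element of~$\cD$ makes the order of this inventory a power of~$2$. This element is a sum of differences $\tau_{f'}-\tau_f$.

For each of these differences, adjoin two copies $X'$ and $X''$ of~$X$ to the current~$\Omega$. The orthogonal complement of $A_\Omega$ in $A_{\Omega\times X'\times X''}$ is
$$(A_\Omega\otimes A_{X'})\oplus(A_\Omega\otimes A_{X'}\otimes A_{X''})\oplus(\CC^\Omega\otimes A_{X''})\oplus(A_{X'}\otimes\CC^{X''}).$$
By Lemma~\ref{l:span}, the first three summands are spanned by pieces on the original base, with inventories
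$$m(n-1)\tau_f,\qquad m(n-1)^2\tau_{f'},\qquad |\Omega|\,\frac{n-1}{h-1}\,\tau_f.$$
Their sum differs from $\tau_{f'}-\tau_f$ by a combination of towers with coefficients divisible by~$s$, which has order a power of~$2$. For the last summand, declare $X'$ to be a new base. Its inventory is a tower multiplied by a multiple of~$n$, and also has order a power of~$2$.

After finitely many such operations, the inventory on every base is a sum of towers and has order a power of~$2$ in~$\cQ$.

\emph{Step 2: making all inventories zero.} Treat the bases in turn. Adjoin a factor~$Y$ of size~$h^r$, and apply Lemma~\ref{l:span}(iii) with $b=0$. This adds
$$|\Omega|(1+h+\cdots+h^{r-1})$$
copies of a tower to the chosen base. This number is divisible by~$s$, so the order of the inventory remains a power of~$2$. Since $h\equiv1\bmod4$ and $|\Omega|$ is odd, the number takes every residue modulo~$2^a$, for arbitrarily large~$r$.

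Choose $r$ so that the total number of towers on the base is divisible by~$2^a$. Then the inventory also lies in~$\cD$, by Lemma~\ref{l:tower}, and hence is zero in~$\cQ$. We can make $\Omega$ as large as we wish in this step.

\emph{Step 3: completing.} Treat the bases in turn once more, and let $J$ be the inventory on the current base. Adjoin a factor of size~$h^r$, and apply Lemma~\ref{l:span}(iii) with $h^b=n$. For $\ell=0$, use the partition into the fibres over the current base. For each $0\le\ell<\lambda$, we obtain
$$T=\frac{|\Omega|}{n}\,(1+h+\cdots+h^{r-1})$$
pieces on every part of a partition into $s^\ell n$ parts.

For $1\le\ell<\lambda$, Proposition~\ref{p:GH}(a) gives a resolvable matrix with $s^\ell n$ parts. Its multiplicity $T_\ell$ was determined once $n$ was chosen. Since $\Omega$ is large, the factor $|\Omega|/n$ is divisible by the part of $T_\ell$ composed of primes dividing~$s$. The second factor of $T$ is divisible by the remaining part whenever $r$ is a multiple of a suitable integer. For such~$r$, all the new pieces with $\ell\ge1$ can be merged into full pieces.

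For $\ell=0$, the new inventory is $TU$. By Lemma~\ref{l:cone}, $J+kk_0U$ is completable for some~$k$, which does not depend on~$r$. Take $r$ so large that $T\ge kk_0$, and complete $J+kk_0U$. Each remaining copy of~$U$ is merged into full pieces by a generalized Hadamard matrix of order~$n$.

When all bases have been treated, $A_\Omega$ is spanned by full pieces, and Lemma~\ref{l:code} gives the required code. For the last base, $r$ can be any large multiple of a fixed integer. So $d=\log_s|\Omega|$ runs through an infinite arithmetic progression.
\end{proof}

\end{document}
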